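\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A converse to Ruelle's theorem for random matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37H15, 47B80, 82B44}
\keywords{Lyapunov exponent, random matrix products, uniform hyperbolicity, density of states}

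\begin{abstract}
We consider i.i.d.\ products of finitely many matrices in $\SL_2(\R)$. Near a uniformly hyperbolic family, the Lyapunov exponent is known to be real analytic in the entries and the probabilities. We prove that it is real analytic near no other family. For three or more matrices, it is not even $C^\infty$ near any other family. The method also applies to the Anderson--Bernoulli model on $\Z^d$. In every dimension, and for every coupling constant outside a set of logarithmic capacity zero, the integrated density of states fails to be analytic at every point of the spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries and main results}

This article determines where the Lyapunov exponent of a random product of finitely many $\SL_2(\R)$ matrices is an analytic function of the data. Uniform hyperbolicity has long been known to be sufficient, and we show that it is necessary.

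Let $X=\{1,\dots,k\}$ with $k\ge2$, and let $\Delta$ be the set of probability vectors on $X$ with positive entries. For $A=(A_i)_{i\in X}\in\SL_2(\R)^k$, $p\in\Delta$ and a word $w=w_1\cdots w_n$, write $A_w=A_{w_n}\cdots A_{w_1}$ and $p_w=p_{w_1}\cdots p_{w_n}$. The \emph{Lyapunov exponent} is
\[
\lambda(A,p)=\lim_{n\to\infty}\frac1n\sum_{|w|=n}p_w\log\|A_w\|.
\]
The family $A$ is \emph{uniformly hyperbolic} if $\|A_w\|\ge c\Lambda^{|w|}$ for all $w$, with some $c>0$ and $\Lambda>1$. These families form an open set $\mathcal H$. A single matrix is \emph{elliptic} if $|\tr|<2$ and \emph{hyperbolic} if $|\tr|>2$.

By Ruelle's theorem \cite{Ru79}, $\lambda(\cdot,p)$ is real analytic on $\mathcal H$. Peres \cite{Pe91,Pe92} proved analyticity in $p$, and this needs only a simple top exponent. Alibabaei \cite[Theorem 1.3]{A26} proved joint analyticity on $\mathcal H\times\Delta$, also for Markov shifts, with a polynomial-time algorithm for each Taylor coefficient.

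Outside $\mathcal H$, the exponent is H\"older continuous near strongly irreducible unbounded families \cite{LP89}. The known obstruction to higher regularity goes back to Halperin \cite[Appendix 3]{ST85}. In its general form, due to Bezerra--Duarte \cite{BD23}, it bounds the H\"older exponent by $H(p)/\lambda$, where $H(p)$ is the entropy. It says nothing when $H(p)\ge\lambda$, as happens near families of rotations, and \cite[Question 3]{BD23} asks whether the exponent is then Lipschitz. Much regularity is in fact possible in this regime. For each $r$, Bourgain \cite{Bo14} found Bernoulli potentials for which the density of states and the Lyapunov exponent are $C^r$ on an interval inside the spectrum. For continuous distributions, they can be $C^\infty$ \cite{ST85} or analytic \cite{KK20} across the whole spectrum.

Our main result shows that for finitely many matrices this regularity has a limit.

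\begin{theorem}\label{thm:main}
Let $A\in\SL_2(\R)^k$ and $p\in\Delta$.
\begin{enumerate}
\item The function $\lambda$ is real analytic on a neighborhood of $(A,p)$ if and only if $A$ is uniformly hyperbolic.
\item Suppose that $k\ge3$, or that $k=2$ and the two matrices are not both elliptic. Then $\lambda$ is $C^\infty$ on a neighborhood of $(A,p)$ if and only if $A$ is uniformly hyperbolic.
\end{enumerate}
\end{theorem}

Families with positive determinants reduce to this case by scaling. The singularities are already present when the probabilities are held fixed.

\begin{theorem}\label{thm:fixed}
Let $A\notin\mathcal H$, and let $U$ be an open neighborhood of $A$.
\begin{enumerate}
\item Suppose that one matrix can be deleted from $A$ so that the rest is still not uniformly hyperbolic. Then for every $p\in\Delta$, the function $\lambda(\cdot,p)$ is not real analytic on $U$.
\item Suppose that $k\ge3$ and some $A_i$ is not hyperbolic. Then for every $p\in\Delta$, the function $\lambda(\cdot,p)$ is not $C^\infty$ on $U$.
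\item There is a Lebesgue null set $Z\subset\Delta$, depending only on $k$, such that the following holds for $p\notin Z$. The function $\lambda(\cdot,p)$ is not real analytic on $U$. It is not $C^\infty$ on $U$ either, except possibly when $k=2$ and both matrices of $A$ are elliptic.
\end{enumerate}
\end{theorem}

Parts (1) and (2) apply in particular to all families of rotations, with $k\ge3$ in part (2). For families containing both singular and invertible matrices, a dichotomy between analyticity and discontinuity was obtained in \cite{DDGK25}.

\medskip

Our obstruction to analyticity is not specific to one dimension. The \emph{Anderson--Bernoulli model} is the operator
\[
(Hu)(n)=\sum_{|n'-n|=1}u(n')+\gamma\,\omega_n\,u(n)\qquad\text{on }\ell^2(\Z^d),
\]
where the $\omega_n\in\{0,1\}$ are i.i.d.\ and not constant, and $\gamma\in\R$. Its spectrum is almost surely $[-2d,2d]+\{0,\gamma\}$; see \cite{CL90}. Let $\mathcal N_\gamma$ be its integrated density of states.

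\begin{theorem}\label{thm:anderson}
Fix $d\ge1$ and the law of $\omega_0$. For every $\gamma$ outside a Borel set of logarithmic capacity zero, $\mathcal N_\gamma$ is not real analytic at any point of the spectrum. If $d=1$, the same holds for the Lyapunov exponent as a function of the energy.
\end{theorem}

The exceptional set has Hausdorff dimension zero, and it necessarily contains $\gamma=0$. Singularities of Lifshitz type are classical at the edges of the spectrum, including internal edges \cite{Me86}. For binary harmonic chains they were also found at ``special frequencies'', which become special once the mass ratio exceeds a threshold \cite{NL86}. Theorem \ref{thm:anderson} covers the whole spectrum, at weak disorder as well as strong, in every dimension.

Some questions are left open. We do not know whether the null set $Z$ can be removed, or whether $\lambda$ can be $C^\infty$ near a pair of elliptic matrices. We do not treat Markov shifts, negative determinants or larger matrices.

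\subsection{Roadmap of the paper}

The difficulty is cancellation. A rare word can produce a singularity of high order, but it competes with exponentially many other words. Positivity of the density of states prevents cancellation only at the level of H\"older continuity. We therefore move some of the matrices in a complex direction. In spectral terms, the corresponding sites become absorbing barriers. Regularity at real parameters is inherited by the absorbing system, and strong absorption aligns the phases of the contributions that survive.

Section \ref{sec:prep} introduces random operators with barriers and attaches one to each family of matrices. Section \ref{sec:analytic} gives a general criterion for non-analyticity and proves Theorem \ref{thm:anderson}. Section \ref{sec:smooth} excludes smoothness near an elliptic matrix. Its main point is that the absorbing resolvent is nearly sectorial, so that Halperin's counting argument applies to derivatives of high order. Section \ref{sec:weights} treats a hyperbolic matrix by analytic continuation in $p$, and completes the proofs.

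Several ingredients are borrowed. Complexifying a monotone parameter is standard in Kotani theory; see \cite{AK15}. Embedding a random cocycle into a Schr\"odinger family is the strategy of \cite{BD23}. The passage from real to complex parameters follows the proof of Hartogs' theorem on separate analyticity, and the limit of strong absorption is a form of the quantum Zeno effect.

\subsection{Example}

Take the Anderson--Bernoulli model with $d=1$ at energy $0$. Suppose that $n-1$ consecutive sites with $\omega=0$ lie between two sites with $\omega=1$, where $n$ is even. The vector $(1,0,-1,0,\dots,\pm1)$ on this block solves the eigenvalue equation everywhere except at those two sites. Its squared norm is $n/2$, while the error is bounded. If $\gamma$ is replaced by $-\ii T$ with $T$ large, this vector produces a resonance at distance of order $1/(nT)$ from $0$. On the other hand, analyticity at $0$ for a non-polar set of real $\gamma$ forces analyticity in a disk of radius $c/T$. Since $n$ is arbitrary, the two are incompatible. Section \ref{sec:analytic} makes this precise.

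\section{Preparation}\label{sec:prep}

Inner products are linear in the first variable. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Random operators with barriers}\label{sub:operators}

Let $\omega=(\omega_n)_{n\in\Z^d}$ be i.i.d.\ letters with law $p$. Fix $D\subset X$, and call $n$ a \emph{barrier site} if $\omega_n\in D$. Let $\Pi$ be the orthogonal projection of $\ell^2(\Z^d)$ onto the barrier sites. Let $J=J_\omega$ be a self-adjoint operator that is measurable in $\omega$, uniformly bounded, and covariant under translations. For real $t$, let $\nu_t$ be the density of states measure of $J-t\Pi$, that is, its averaged spectral measure at $\delta_0$.

For complex $s,t$ we have
\begin{equation}\label{eq:dissip}
\Im\ip{(s+t\Pi-J)u}{u}=\Im s\,\|u\|^2+\Im t\,\|\Pi u\|^2.
\end{equation}
Hence $G(s,t)=(s+t\Pi-J)^{-1}$ exists when $\Im s+\min\{\Im t,0\}>0$. On this domain the functions
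\[
g_M(s,t)=\E\ip{G(s,t)^M\delta_0}{\delta_0}\qquad(M\ge1)
\]
are holomorphic, and
\begin{equation}\label{eq:basic}
|g_M(s,t)|\le\big(\Im s+\min\{\Im t,0\}\big)^{-M},\qquad \partial_sg_M=-Mg_{M+1}.
\end{equation}

\begin{lemma}\label{lem:boundary}
Let $t$ be real. Put $\mathcal N(E)=\nu_t((-\infty,E])$ and $L(E)=\int\log|E-x|\,d\nu_t(x)$ for $E\in\R$.
\begin{enumerate}
\item If $\mathcal N$ or $L$ is real analytic at $0$, then $g_1(\cdot,t)$ extends holomorphically from the upper half-plane to a neighborhood of $0$.
\item If $L$ is $C^\infty$ near $0$, then $\sup_{0<y\le1}|g_M(\ii y,t)|<\infty$ for every $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $F(s)=\int\log(s-x)\,d\nu_t(x)$ satisfies $F'=g_1(\cdot,t)$ in the upper half-plane. Its real and imaginary parts are the Poisson integrals of $L$ and $\pi(1-\mathcal N)$. If the boundary function is analytic at $0$, its Poisson integral extends harmonically across $0$ by reflection. If it is $C^\infty$ near $0$, its Poisson integral is $C^\infty$ up to the boundary near $0$. Finally, $F'$ is expressed by the gradient of either $\Re F$ or $\Im F$.
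\end{proof}

\subsection{Potential theory}

A set is \emph{polar} if it has logarithmic capacity zero. A countable union of Borel polar sets is polar, and has Lebesgue measure zero in $\R$. We use the following theorem of Brelot--Cartan and Hartogs.

\begin{theorem}[{\cite[Theorem 3.4.3]{Ra95}}]\label{thm:BC}
Let $\varphi_M$ be subharmonic functions on a planar domain, locally uniformly bounded above. Let $\varphi=\limsup_M\varphi_M$, and let $\varphi^*$ be its upper semicontinuous regularization. Then $\varphi=\varphi^*$ outside a Borel polar set. If $\varphi\le a$ on an open set and $\varepsilon>0$, then on each compact subset $\varphi_M\le a+\varepsilon$ for all large $M$.
\end{theorem}

We also use the two-constants theorem \cite[Section 4.3]{Ra95}. Let $h$ be holomorphic near the closed upper half-plane, with $|h|\le b$ on that half-plane and $|h|\le a$ on a measurable set $I\subset\R$. Then
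\begin{equation}\label{eq:two}
|h(\ii T)|\le a^\eta b^{1-\eta},\qquad \eta=\frac1\pi\int_I\frac{T\,dx}{x^2+T^2}.
\end{equation}

\subsection{The Jacobi matrix of a family}\label{sub:jacobi}

\begin{definition}
A \emph{frame} for $A\in\SL_2(\R)^k$ is a family of unit vectors $e_i\in\R^2$, $i\in X$, such that
\[
c_{ij}:=\det(e_j,A_je_i)\neq0\qquad\text{for all }i,j\in X.
\]
\end{definition}

This is an open condition on $(A,e)$. If no $A_i$ equals $\pm I$, then no $c_{ij}$ vanishes identically as a function of $e$, so frames are dense. Given a frame and $D\subset X$, define a deformation of $A$ by
\[
A_i(s,t)v=A_iv+\big(s+t\,\mathbf 1_D(i)\big)\det(e_i,A_iv)\,e_i.
\]
These matrices have determinant one, and $A(0,0)=A$. We take $d=1$.

\begin{lemma}\label{lem:jacobi}
There is a real Jacobi matrix
\[
(Ju)_n=\frac{u_{n+1}}{c_n}+\frac{u_{n-1}}{c_{n-1}}+\beta_nu_n,\qquad c_n=c_{\omega_n\omega_{n+1}},\quad\beta_n=\beta(\omega_{n-1},\omega_n,\omega_{n+1}),
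\]
with the following properties. If $v_n=A_{\omega_n}(s,t)v_{n-1}$, then $u_n=\det(e_{\omega_n},v_n)$ solves $Ju=(s+t\Pi)u$. The map $v_n\mapsto(u_n,u_{n+1})$ is a linear isomorphism depending only on $\omega_n,\omega_{n+1}$. For real $s,t$,
\begin{equation}\label{eq:thouless}
\lambda\big(A(s,t),p\big)=\int\log|s-x|\,d\nu_t(x)+\E\log|c_0|.
\end{equation}
\end{lemma}

\begin{proof}
Abbreviate $A_{\omega_n},e_{\omega_n}$ to $A_n,e_n$. Put $x_n=s+t\mathbf 1_D(\omega_n)$ and $z_n=A_nv_{n-1}$. Then $u_n=\det(e_n,z_n)$ and $v_n=z_n+x_nu_ne_n$. Consequently
\[
u_{n+1}=\det(A_{n+1}^{-1}e_{n+1},v_n)=\det(A_{n+1}^{-1}e_{n+1},z_n)+c_nx_nu_n,\qquad u_{n-1}=\det(A_ne_{n-1},z_n).
\]
The vector $f_n=A_{n+1}^{-1}e_{n+1}/c_n+A_ne_{n-1}/c_{n-1}$ satisfies $\det(f_n,e_n)=1-1=0$. Define $\beta_n$ by $f_n=-\beta_ne_n$. Then
\[
\frac{u_{n+1}}{c_n}+\frac{u_{n-1}}{c_{n-1}}=\det(f_n,z_n)+x_nu_n=(x_n-\beta_n)u_n,
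\]
which is the required equation. The map $v_n\mapsto(u_n,u_{n+1})$ has determinant $\pm c_n\ne0$ and takes finitely many values. Hence $\lambda(A(s,t),p)$ is the Lyapunov exponent of $J-t\Pi$ at energy $s$, and \eqref{eq:thouless} is the Thouless formula; see \cite{CS83} and \cite[Chapter 5]{Te00}.
\end{proof}

Write $J_N$ for the restriction of $J$ to $[1,N]$. The next lemma is Halperin's counting argument.

\begin{lemma}\label{lem:count}
Suppose that for some $\zeta\in X^\Z$ and $\theta<1$, the recursion $v_n=A_{\zeta_n}v_{n-1}$ has a nonzero solution with
\begin{equation}\label{eq:localized}
\|v_n\|\le C\theta^{|n|}\ \text{ for all }n,\qquad v_n\parallel e_{\zeta_n}\ \text{ whenever }\zeta_n\in D.
\end{equation}
Put
\[
y_r=C'\theta^r,\qquad\rho_r=\frac1{2r+3}\prod_{|n|\le r+1}p_{\zeta_n},
\]
with $C'$ sufficiently large. Then for each large $r$, almost surely there are subspaces $W_N\subset\ell^2([1,N])$ such that $\dim W_N/N\to\rho_r$ and
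\[
\Pi u=0,\qquad\|J_Nu\|\le y_r\|u\|\qquad(u\in W_N).
\]
\end{lemma}

\begin{proof}
The associated sequence $(u_n)$ is nonzero, decays like $\theta^{|n|}$, vanishes at barrier sites, and solves $J_\zeta u=0$. Its restriction $u'$ to $[-r,r]$ therefore satisfies $\|J_\zeta u'\|\le y_r\|u'\|$. The vector $J_\zeta u'$ is supported in $[-r-1,r+1]$ and depends only on the letters there. Cut $[1,N]$ into consecutive blocks of length $2r+3$, and place a translate of $u'$ in each block on which $\omega$ reads $\zeta_{-r-1}\cdots\zeta_{r+1}$. These translates have disjoint supports, and so do their images under $J_N$. Let $W_N$ be their span, and apply the law of large numbers.
\end{proof}

\section{Failure of analyticity}\label{sec:analytic}

\subsection{Trapped states}

We work in the general setting of Subsection \ref{sub:operators}. Define the space of \emph{trapped states} by
\[
K=K_\omega=\{u\in\ell^2(\Z^d):\ \Pi u=0,\ (1-\Pi)Ju=0\}.
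\]
For $u\in K$, the vector $Ju$ is supported on the barrier sites and measures the leakage of $u$.

\begin{theorem}\label{thm:criterion}
Suppose that for every $\varepsilon>0$, with positive probability there is a nonzero $u\in K$ with $\|Ju\|\le\varepsilon\|u\|$. Then for all real $t$ outside a Borel polar set, $g_1(\cdot,t)$ has no holomorphic extension to a neighborhood of $0$.
\end{theorem}

The proof rests on two lemmas.

\begin{lemma}\label{lem:spread}
If the conclusion of Theorem \ref{thm:criterion} fails, then there are $c,C>0$ such that for every $T\ge1$, the function $g_1(\cdot,\ii T)$ extends holomorphically to $|s|<c/T$ and is bounded there by $CT$.
\end{lemma}

\begin{proof}
We have the Taylor expansion
\begin{equation}\label{eq:taylor}
g_1(s,t)=\sum_{M\ge1}g_M(\ii,t)(\ii-s)^{M-1}.
\end{equation}
The functions $\varphi_M(t)=M^{-1}\log|g_M(\ii,t)|$ are subharmonic on $\Im t>-1$, and locally uniformly bounded above by \eqref{eq:basic}. Let $\varphi=\limsup\varphi_M$. Suppose that $t$ is real and $g_1(\cdot,t)$ extends to a neighborhood of $0$. Then it is holomorphic near the closed disk $|s-\ii|\le1$, so $\varphi(t)<0$.

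By assumption, such a $t$ exists outside the polar set of Theorem \ref{thm:BC}. For this $t$ we have $\varphi^*(t)<0$, so $\varphi$ is below a negative constant on a neighborhood of $t$. Theorem \ref{thm:BC} now gives a real interval $I$ and $a>0$ such that $|g_M(\ii,\cdot)|\le e^{-aM}$ on $I$ for all large $M$. Also $|g_M(\ii,\cdot)|\le1$ on the closed upper half-plane, for all $M$. The number $\eta$ in \eqref{eq:two} is at least a constant times $1/T$. Hence, for suitable $c,C$,
\[
|g_M(\ii,\ii T)|\le Ce^{-2cM/T}\qquad(M\ge1,\ T\ge1).
\]
If $|s|<c/T$, then $|\ii-s|\le e^{c/T}$. Thus \eqref{eq:taylor} converges at $t=\ii T$, and its sum is $O(T)$.
\end{proof}

Let $P$ be the orthogonal projection onto $K=\ker\big(\Pi+J(1-\Pi)J\big)$, and put $B=PJ^2P$. Both operators are measurable and covariant. Define a measure on $[0,\infty)$ by
\[
\kappa(I)=\E\|\mathbf 1_I(B)P\delta_0\|^2.
\]

\begin{lemma}\label{lem:zeno}
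For $\Im\sigma>0$,
\[
\lim_{T\to\infty}\frac1T\,g_1\Big(\frac\sigma T,\ii T\Big)=\int\frac{d\kappa(x)}{\sigma+\ii x}.
\]
\end{lemma}

\begin{proof}
Fix $\omega$ and $f\in\ell^2(\Z^d)$. The vector $u_T=T^{-1}G(\sigma/T,\ii T)f$ solves
\begin{equation}\label{eq:scaled}
f=\sigma u_T+\ii T^2\Pi u_T-TJu_T.
\end{equation}
Pairing with $u_T$ gives $\Im\sigma\,\|u_T\|^2+T^2\|\Pi u_T\|^2\le\|f\|\|u_T\|$. Hence $\|u_T\|\le\|f\|/\Im\sigma$, and $b_T=T\Pi u_T$ is bounded. Let $(u,b)$ be a weak limit of $(u_T,b_T)$ along a sequence $T\to\infty$. Then $\Pi u=0$ and $\Pi b=b$. Dividing \eqref{eq:scaled} by $T$, we obtain $Ju=\ii b$. In particular $u\in K$.

Now pair \eqref{eq:scaled} with $u'\in K$. Since $\Pi u'=0$ and $Ju'=\Pi Ju'$,
\[
\ip f{u'}=\sigma\ip{u_T}{u'}-\ip{b_T}{Ju'}\ \longrightarrow\ \sigma\ip u{u'}+\ii\ip{Ju}{Ju'}.
\]
Therefore $u=(\sigma+\ii B)^{-1}Pf$. The limit is unique, so $u_T\to u$ weakly. Take $f=\delta_0$ and use dominated convergence in $\omega$.
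\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that the conclusion fails. By Lemma \ref{lem:spread}, the functions $T^{-1}g_1(\sigma/T,\ii T)$ are holomorphic and uniformly bounded on $|\sigma|<c$. By Montel's theorem and Lemma \ref{lem:zeno}, the function $\int(\sigma+\ii x)^{-1}d\kappa(x)$ extends holomorphically from the upper half of this disk to the whole disk. The extension agrees with the integral off the ray $-\ii[0,\infty)$, because the slit disk is connected. Stieltjes inversion gives $\kappa([0,c))=0$.

By covariance, almost surely $\mathbf 1_{[0,c)}(B)P\delta_n=0$ for every $n$. Hence almost surely
\[
\|Ju\|^2=\ip{Bu}u\ge c\|u\|^2\qquad(u\in K),
\]
contrary to the hypothesis.
\end{proof}

\subsection{The Anderson--Bernoulli model}

\begin{proof}[Proof of Theorem \ref{thm:anderson}]
Let $H_0$ be the operator $H$ with $\gamma=0$. Fix integers $0<a_j<m$ for $1\le j\le d$, and put
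\[
E_*=2\sum_{j=1}^d\cos\frac{\pi a_j}m,\qquad J=H_0-E_*.
\]
Let the barrier sites be those with $\omega_n=1$. Then $H-E_*=J-t\Pi$ with $t=-\gamma$.

Let $n$ be a multiple of $m$. Define $u(x)=\prod_j\sin(\pi a_jx_j/m)$ on the box $\{1,\dots,n-1\}^d$, and $u=0$ elsewhere. The vector $Ju$ is supported on the outer boundary of the box, where $|Ju|\le1$. Thus
\[
\|u\|^2=(n/2)^d,\qquad\|Ju\|^2\le2d\,n^{d-1}.
\]
With positive probability, $\omega=0$ on the box and $\omega=1$ on its outer boundary, and then $u\in K$. As $n$ is arbitrary, Theorem \ref{thm:criterion} applies. By Lemma \ref{lem:boundary}, $\mathcal N_\gamma$ is not analytic at $E_*$ for $\gamma$ outside a Borel polar set. When $d=1$, the Thouless formula gives the same for the Lyapunov exponent.

Since $H-\gamma-E_*=J-\gamma(1-\Pi)$, exchanging the two letters gives the same conclusion at $\gamma+E_*$. There are countably many energies $E_*$, and they are dense in $[-2d,2d]$. Take the union of the polar sets, and note that the set of points of analyticity is open.
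\end{proof}

\subsection{An elliptic product that omits a letter}

\begin{proposition}\label{prop:analytic}
Let $U\subset\SL_2(\R)^k$ be open. Suppose that $A_w$ is elliptic for some $A\in U$ and some word $w$ that omits a letter. Then for every $p\in\Delta$, the function $\lambda(\cdot,p)$ is not real analytic on $U$.
\end{proposition}

\begin{proof}
Say $w$ omits $k$, and put $D=\{k\}$. After a perturbation no $A_i$ equals $\pm I$, and we fix a frame. The perturbations below are small enough that we remain in $U$ and the frame remains a frame.

The function $\tr A_w$ is analytic on the connected manifold $\SL_2(\R)^{k-1}$. It is not constant, since it equals $2$ at $(I,\dots,I)$. Hence it is not constant on any open set. Perturbing $A_1,\dots,A_{k-1}$, we can make $A_w$ conjugate to the rotation by $\pi a/m$, where $m$ is an arbitrarily large prime and $m\nmid a$. The conjugating matrices stay bounded, so each orbit of $A_w$ in the projective line is $O(1/m)$-dense. After multiplying $A_k$ on the right by a rotation of angle $O(1/m)$, we therefore have
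\[
A_kA_w^je_k\parallel e_k\qquad\text{for some }j\ge1.
\]
Since $A_w^m=\pm I$, the same holds with $j+lm$ in place of $j$, for every $l\ge0$.

Suppose that $\omega$ reads $k\,w^{j+lm}\,k$ on $[0,n+1]$. Consider the solution at $(s,t)=(0,0)$ with $v_0=e_k$. Then $u_0=u_{n+1}=0$. Let $u$ be the restriction of $(u_r)$ to $[1,n]$. Then $u\in K$, and $Ju$ is supported on $\{0,n+1\}$. The entries of $u$ are bounded independently of $l$, and $|u_r|=|c_{kw_1}|$ whenever $r\equiv1\pmod{m|w|}$. Thus $\|Ju\|/\|u\|\to0$ as $l\to\infty$.

By Theorem \ref{thm:criterion}, Lemma \ref{lem:boundary} and \eqref{eq:thouless}, there are arbitrarily small real $t$ for which $s\mapsto\lambda(A(s,t),p)$ is not analytic at $0$.
\end{proof}

\section{Failure of smoothness near an elliptic matrix}\label{sec:smooth}

\noindent\textbf{Overview of this section.}
We prove the following statement.

\begin{proposition}\label{prop:smooth}
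Let $k\ge3$, and let $U\subset\SL_2(\R)^k$ be an open set containing a family with an elliptic member. Then for every $p\in\Delta$, the function $\lambda(\cdot,p)$ is not $C^\infty$ on $U$.
\end{proposition}

Smoothness at real $t$ is inherited at $t=\ii T$, but without useful uniformity in $T$. We must therefore find a singularity at a fixed $T$, and cannot pass to the limit as in Lemma \ref{lem:zeno}. Subsection \ref{sub:plant} perturbs the family so that \eqref{eq:localized} holds. Subsections \ref{sub:runs} and \ref{sub:sector} show that the resolvent is nearly sectorial. Subsection \ref{sub:bounds} compares the resulting lower bound with the upper bound that smoothness would give.

\subsection{A localized solution that avoids the barriers}\label{sub:plant}

Relabeling and conjugating, we may assume that $U$ contains a family in which $A_1$ is a rotation. Put $D=X\setminus\{1\}$.

\begin{lemma}\label{lem:plant}
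There are a family $A\in U$ and a frame such that $A_1$ is a rotation with $A_1^m=\pm I$ for some $m\ge1$, and \eqref{eq:localized} holds for some $\zeta$.
\end{lemma}

\begin{proof}
Perturb so that $A_2$ and $A_3$ are not rotations and no $A_i$ equals $\pm I$. Since frames are dense, there is one with
\[
\|A_2^{-1}e_2\|<1<\|A_3^{-1}e_3\|.
\]
All these conditions are open. Replace $A_1$ by a nearby rotation through $\pi a_0/m$, where $m$ is a large prime and $m\nmid a_0$. Move $e_3$ by $O(1/m)$ so that $e_3\parallel A_1^je_2$ for some $j\ge1$. Then multiply $A_2$ and $A_3$ on the right by rotations of angle $O(1/m)$ so that, for some $a,b\ge1$,
\[
A_2A_1^ae_2=\alpha_2e_2,\qquad A_3A_1^be_3=\alpha_3e_3.
\]
Here $|\alpha_i|=1/\|A_i^{-1}e_i\|$, so $|\alpha_2|>1>|\alpha_3|$. Let
\[
\zeta=\cdots(1^a2)(1^a2)(1^{j+b}3)(1^b3)(1^b3)\cdots,
\]
with the last letter $2$ at position $0$, and let $v_0=e_2$. At each letter $2$ the solution is parallel to $e_2$, and at each letter $3$ it is parallel to $e_3$. It decays exponentially in both directions.
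\end{proof}

We fix this family and frame for the rest of the section.

\subsection{Runs}\label{sub:runs}

A \emph{run} is a block $R$ of consecutive letters $1$ with a barrier site on each side. Let $J_R$ be the restriction of $J$ to $R$, and let $V_R:\C^2\to\ell^2(R)$ be the block of $J$ from the two neighboring barrier sites to $R$. Let $P_R$ be the orthogonal projection onto $\ker J_R$, and let
\[
\Gamma_R(s)=(s-J_R)^{-1}(1-P_R)
\]
be the reduced resolvent.

\begin{lemma}\label{lem:runs}
There are $\delta,C>0$ such that for every run $R$ of length $n$ and $0<y\le\delta/n$,
\[
\|\Gamma_R(\ii y)\|\le n/\delta,\qquad\|V_R^*\Gamma_R(\ii y)V_R\|\le C.
\]
\end{lemma}

\begin{proof}
Let $R=[1,n]$, $\omega_0=i$ and $\omega_{n+1}=j$. The matrix $A_1(s)=A_1(s,t)$ does not depend on $t$. By the proof of Lemma \ref{lem:jacobi}, the solutions $(u_0,\dots,u_{n+1})$ of $(Ju)_r=su_r$, $1\le r\le n$, are parametrized by $v_0\in\C^2$ through $v_r=A_1(s)^rv_0$. The map $v_0\mapsto(u_0,u_{n+1})$ has determinant $\pm\phi(ns)$, where
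\[
\phi(z)=\det\big(e_j,A_jA_1(z/n)^ne_i\big).
\]
In particular, $s$ is an eigenvalue of $J_R$ exactly when $\phi(ns)=0$. Since $A_1$ is a rotation, $\|A_1(s)^r\|\le C$ for $r\le n$ and $|s|\le1/n$. So $\phi$ is uniformly bounded on the unit disk.

As $A_1$ has finite order, $\phi(0)$ takes finitely many values. Suppose that $\phi(0)=0$. Then $A_jA_1^ne_i=\alpha e_j$, where $\alpha\ne0$ also takes finitely many values. Put $q_r=\det(e_1,A_1^re_i)$. Differentiating the product gives
\[
\phi'(0)=\frac1n\sum_{r=1}^nq_r\det\big(e_j,A_jA_1^{n-r}e_1\big)=-\frac1{\alpha n}\sum_{r=1}^nq_r^2.
\]
We have $|q_r|=|c_{i1}|$ for $r\equiv1\pmod m$. Thus in every case either $|\phi(0)|\ge c$, or $\phi(0)=0$ and $|\phi'(0)|\ge c$. By Cauchy's estimates there is $\delta\in(0,1)$, independent of $R$, such that $\phi\neq0$ on $0<|z|\le\delta$ and $|\phi|\ge c$ on $|z|=\delta$. This proves the first bound.

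Let $|s|=\delta/n$. Then $\|v_0\|\le C(|u_0|+|u_{n+1}|)$, and the same bound holds for $u_1$ and $u_n$. The matrix $V_R^*(s-J_R)^{-1}V_R$ sends $(u_0,u_{n+1})$ to $(u_1/c_0,u_n/c_n)$, so its norm is at most $C$. Its residue $V_R^*P_RV_R$ at $0$ therefore has norm at most $C\delta/n$. Subtracting the pole, we find $\|V_R^*\Gamma_R(s)V_R\|\le2C$ on this circle. The maximum principle gives the second bound.
\end{proof}

\subsection{A sectorial estimate}\label{sub:sector}

Fix integers $N,n_0\ge1$. Call a run \emph{short} if its length is at most $n_0$ and both its neighbors lie in $[1,N]$. Let $\widetilde\Pi$ be the projection onto the sites of $[1,N]$ that belong to no short run. Write
\[
\widetilde G=(\ii y+\ii T\widetilde\Pi-J_N)^{-1}=Y-\ii S,\qquad Y=Y^*,\quad S=S^*.
\]

\begin{lemma}\label{lem:sector}
There is $C_0$, depending only on the family and the frame, such that for $T>0$ and $0<y\le\delta/n_0$,
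\[
S\ge0,\qquad\pm Y\le\frac{C_0}T\,S+C_0n_0^2.
\]
\end{lemma}

\begin{proof}
Put $V=(1-\widetilde\Pi)J_N\widetilde\Pi$, and let $\Gamma$ be the direct sum of the $\Gamma_R(\ii y)$ over the short runs, extended by zero. Each site is a neighbor of at most two runs. So Lemma \ref{lem:runs} gives $\|\Gamma\|\le n_0/\delta$ and $\|V^*\Gamma V\|\le C$.

Let $u=\widetilde Gf$, and decompose it orthogonally as $u=b+u^0+u'$. Here $b=\widetilde\Pi u$, and $u^0$ is the component in the direct sum of the spaces $\ker J_R$. The equation
\[
f=\ii yu+\ii Tb-J_Nu
\]
gives $\ip{Sf}f=y\|u\|^2+T\|b\|^2$ and $u'=\Gamma(f+Vb)$. Pairing it with $u^0$ and with $b$, and taking real parts, we obtain
\begin{align*}
\Re\ip f{u^0}&=-\Re\ip{Vb}{u^0},\\
\Re\ip fb&=-\ip{J_Nb}b-\Re\ip{Vb}{u^0}-\Re\ip{Vb}{u'}.
\end{align*}
These identities allow us to eliminate the resonant component $u^0$:
\[
\ip{Yf}f=\Re\ip fu=2\Re\ip fb+\ip{J_Nb}b+\Re\ip{f+Vb}{u'}.
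\]
Substituting $u'=\Gamma(f+Vb)$ and using the two bounds on $\Gamma$,
\[
|\ip{Yf}f|\le C\|b\|^2+Cn_0\|f\|\|b\|+Cn_0\|f\|^2\le C_0\|b\|^2+C_0n_0^2\|f\|^2.
\]
Finally, $\|b\|^2\le\ip{Sf}f/T$.
\end{proof}

\subsection{Lower and upper bounds}\label{sub:bounds}

Let $y_r$ and $\rho_r$ be as in Lemma \ref{lem:count}.

\begin{lemma}\label{lem:lower}
There are $M\ge1$ and $T>0$ such that $|g_M(\ii y_r,\ii T)|\to\infty$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Since $\rho_r$ decays at most exponentially, we can fix $M$ such that $\rho_ry_r^{-M}$ grows exponentially. Put $T=8MC_0$. For large $r$, apply Lemma \ref{lem:sector} with $y=y_r$ and $n_0=r^2$.

We use the normalized Schatten norm $\|Q\|_M=(N^{-1}\tr|Q|^M)^{1/M}$. If $Q$ is Hermitian and $\pm Q\le Q'$, then $\|Q\|_M\le\|Q'\|_M$; this follows from Jensen's inequality in an eigenbasis of $Q$. Hence
\[
\|Y\|_M\le\frac{\|S\|_M}{8M}+C_0r^4.
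\]
Suppose that $\|S\|_M\ge8MC_0r^4$. Then $\|Y\|_M\le\|S\|_M/(4M)$, so $(\|S\|_M+\|Y\|_M)^M\le\frac43\|S\|_M^M$. Expand $(Y-\ii S)^M$ and apply H\"older's inequality to each term containing $Y$. Since $S\ge0$, we get
\[
\frac1N|\tr\widetilde G^M|\ge2\|S\|_M^M-(\|S\|_M+\|Y\|_M)^M\ge\frac23\|S\|_M^M\ge\frac12\|\widetilde G\|_M^M.
\]
If instead $\|S\|_M<8MC_0r^4$, then $\|\widetilde G\|_M\le10MC_0r^4$. In both cases,
\begin{equation}\label{eq:trace}
\frac1N|\tr\widetilde G^M|\ge\frac12\|\widetilde G\|_M^M-Cr^{4M}.
\end{equation}

Let $\ell_N$ be the rank of $\widetilde\Pi-\Pi$ on $[1,N]$. By the ergodic theorem, almost surely
\[
\limsup_{N\to\infty}\frac{\ell_N}N\le\varepsilon_r:=(r^2+1)\,p_1^{r^2+1}.
\]
On $W_N\cap\ker\widetilde\Pi$ we have $\|\widetilde G^{-1}u\|\le2y_r\|u\|$. So $\widetilde G$ has at least $\dim W_N-\ell_N$ singular values of size at least $1/(2y_r)$, and
\begin{equation}\label{eq:singular}
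\liminf_{N\to\infty}\|\widetilde G\|_M^M\ge(\rho_r-\varepsilon_r)(2y_r)^{-M}.
\end{equation}

By the resolvent identity, $\widetilde G^M$ differs from the compression of $G(\ii y_r,\ii T)^M$ to $[1,N]$ by a matrix of rank at most $M(\ell_N+4)$ and norm at most $2y_r^{-M}$. The normalized trace of that compression tends to $g_M(\ii y_r,\ii T)$ almost surely. Combining this with \eqref{eq:trace} and \eqref{eq:singular},
\[
|g_M(\ii y_r,\ii T)|\ge\tfrac12\rho_r(2y_r)^{-M}-C\varepsilon_ry_r^{-M}-Cr^{4M}.
\]
The first term grows exponentially, and $\varepsilon_ry_r^{-M}\to0$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $I\subset\R$ be a bounded open interval. Suppose that $s\mapsto\lambda(A(s,t),p)$ is $C^\infty$ near $0$ for each $t\in I$. Then $\sup_{0<y\le1}|g_M(\ii y,\ii T)|<\infty$ for all $M\ge1$ and $T>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:thouless} and Lemma \ref{lem:boundary}, the measurable function $t\mapsto\sup_{0<y\le1}|g_{M'}(\ii y,t)|$ is finite on $I$ for every $M'$. Hence it is bounded on a subset of $I$ of measure at least $|I|/2$. By \eqref{eq:basic} and \eqref{eq:two}, there is $\eta>0$, depending only on $I$ and $T$, such that
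\[
|g_{M'}(\ii y,\ii T)|\le C_{M'}\,y^{-(1-\eta)M'}\qquad(0<y\le1,\ M'\ge1).
\]
Choose $M'$ with $\eta M'>M$, and a non-integer $a$ with $(1-\eta)M'\le a<M'-M$. Then $g_{M'}(\ii y,\ii T)=O(y^{-a})$. Integrating the identity $\partial_sg_j=-jg_{j+1}$ from $\ii$ to $\ii y$ lowers the exponent by one, until the function becomes bounded. After $M'-M$ integrations we find that $g_M(\ii y,\ii T)$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
We have $A(s,t)\in U$ for small real $s,t$. If $\lambda(\cdot,p)$ were $C^\infty$ on $U$, Lemma \ref{lem:upper} would contradict Lemma \ref{lem:lower}.
\end{proof}

\section{Analytic continuation in the probabilities}\label{sec:weights}

\noindent\textbf{Overview of this section.}
When a hyperbolic matrix has probability close to $1$, Halperin's argument produces a singularity directly. We transport this singularity to almost every probability vector, and then prove the main theorems.

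\subsection{A uniform version of Peres' theorem}

Fix a positive probability vector $p'$ on $\{2,\dots,k\}$, and put $p(q)=(1-q,\,qp')$. A family is \emph{strongly irreducible} if it preserves no nonempty finite set of lines, and \emph{unbounded} if its products are unbounded. The next lemma is proved by the method of \cite{Pe91}. We include the proof because we need uniformity in $A$.

\begin{lemma}\label{lem:peres}
Let $\mathcal K$ be a compact set of strongly irreducible unbounded families, and let $Q\subset(0,1)$ be a compact interval. There is a connected complex neighborhood $\Omega$ of $Q$ on which the functions $q\mapsto\lambda(A,p(q))$, $A\in\mathcal K$, extend holomorphically with a common bound.
\end{lemma}

\begin{proof}
Fix $(A,q)\in\mathcal K\times Q$ and write $z=p(q)$. By Furstenberg's theory \cite[Part A, Chapters II and III]{BL85}, $n^{-1}\sum_{|w|=n}z_w\log\|A_wv\|$ converges to $\lambda(A,z)>0$, uniformly in unit vectors $v$. Choose $n$ for which it is everywhere positive. For small $\alpha>0$ we then have
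\[
\sup_{\|v\|=1}\sum_{|w|=n}|z_w|\,\|A_wv\|^{-2\alpha}<\theta
\]
with some $\theta<1$. This inequality persists on a neighborhood of $(A,q)$ in $\SL_2(\R)^k\times\C$, and we work on such a neighborhood.

Let $\mathcal Ph(x)=\sum_iz_ih(A_ix)$ act on functions on the projective line. We represent lines by unit vectors, and let $|\cdot|_\alpha$ be the H\"older seminorm for the distance $|\det(x,x')|$. A matrix $A_w$ multiplies this distance by $\|A_wx\|^{-1}\|A_wx'\|^{-1}$. By the Cauchy--Schwarz inequality, $|\mathcal P^nh|_\alpha\le\theta|h|_\alpha$. Put $h(x)=\sum_iz_i\log\|A_ix\|$, and fix $x_0$. Since $\sum_iz_i=1$,
\[
|\mathcal P^{j+1}h(x_0)-\mathcal P^jh(x_0)|\le C|\mathcal P^jh|_\alpha\le C\theta^{j/n}.
\]
So the functions $\mathcal P^jh(x_0)$, which are polynomials in $q$, converge uniformly. For $A\in\mathcal K$ and real $q\in(0,1)$, their Ces\`aro means converge to $\lambda(A,p(q))$. The polynomials do not depend on the chosen neighborhood, so the lemma follows by compactness.
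\end{proof}

\subsection{A hyperbolic matrix and an elliptic product}

\begin{proposition}\label{prop:hyperbolic}
Let $U\subset\SL_2(\R)^k$ be an open set containing a family with a hyperbolic member and an elliptic product. Then for Lebesgue almost every $p\in\Delta$, the function $\lambda(\cdot,p)$ is not $C^\infty$ on $U$.
\end{proposition}

\begin{proof}
Relabel, and replace $U$ by a connected open subset on which $A_1$ is hyperbolic, $A_w$ is elliptic with nonzero trace, and no $A_i$ equals $\pm I$. Every family in $U$ is unbounded and strongly irreducible. Indeed, a finite invariant set of lines would consist of eigenlines of $A_1$, and $A_w$ preserves no set of one or two lines.

\smallskip
\emph{Step 1: a singularity for $p_1$ close to $1$.}
As in the proof of Proposition \ref{prop:analytic}, there is a path in $U$ along which the rotation angle $\vartheta$ of $A_w$ is not constant. Conjugate $A_w$ to a rotation, continuously along the path. In these coordinates, the angle from the contracting line of $A_1$ to the image under $A_w^n$ of its expanding line is $n\vartheta+\psi$, where $\psi$ is continuous and independent of $n$. For large $n$ this angle varies by more than $\pi$. So for some $A\in U$, the matrix $A_w^n$ maps the expanding line of $A_1$ to the contracting line.

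Fix this $A$ and a frame, and take $D=\varnothing$. Choose a compact interval $I$ centered at $0$ such that $A(s,0)\in U$ for $s\in I$, and put $f_p(s)=\lambda(A(s,0),p)$. Let $\Lambda>1$ be the spectral radius of $A_1$. The sequence $\zeta=\cdots111\,w^n\,111\cdots$ satisfies \eqref{eq:localized} with $\theta=1/\Lambda$. By Lemma \ref{lem:count} and the min--max principle, $\nu_0([-y_r,y_r])\ge\rho_r$. Therefore
\[
|g_1(\ii y_r,0)|\ge\frac{\rho_r}{2y_r}\ge\frac cr\,(p_1^2\Lambda)^r.
\]
By Lemma \ref{lem:boundary} and \eqref{eq:thouless}, $f_p$ is not $C^\infty$ near $0$ if $p_1^2\Lambda>1$.

\smallskip
\emph{Step 2: almost every $p$.}
Let $\nabla_h^M$ denote the $M$-th finite difference with step $h>0$, and put
\[
\Phi_M(p)=\sup\big\{h^{-M}|\nabla_h^Mf_p(s)|:\ [s,s+Mh]\subset I\big\}.
\]
These functions are Borel, since $\lambda$ is continuous on $U\times\Delta$ by the proof of Lemma \ref{lem:peres}. If $\lambda(\cdot,p)$ is $C^\infty$ on $U$, then every $\Phi_M(p)$ is finite. By Fubini's theorem, it suffices to show for each $p'$ that the set of $q\in(0,1)$ with all $\Phi_M(p(q))$ finite is null.

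Suppose it is not. Discarding sets of summably small measure, we find a compact set $Q'\subset(0,1)$ of positive measure on which $\Phi_M(p(q))\le C_M$ for every $M$. Choose $q_0\in(0,1)$ with $(1-q_0)^2\Lambda>1$. Apply Lemma \ref{lem:peres} to $\mathcal K=\{A(s,0):s\in I\}$ and an interval $Q\supset Q'\cup\{q_0\}$. The function $q\mapsto\nabla_h^Mf_{p(q)}(s)$ is bounded by $2^MC$ on $\Omega$ and by $C_Mh^M$ on $Q'$. Since $Q'$ is not polar, the two-constants theorem gives $\eta>0$, independent of $M,s,h$, such that
\[
|\nabla_h^Mf_{p(q_0)}(s)|\le C_M'\,h^{\eta M}.
\]
A continuous function whose $M$-th differences are uniformly $O(h^a)$ is $C^j$ for every integer $j<\min\{a,M\}$. This is a standard consequence of Marchaud's inequalities \cite[Chapters 2 and 6]{DL93}. As $M$ is arbitrary, $f_{p(q_0)}$ is $C^\infty$ near $0$, contradicting Step 1.
\end{proof}

\subsection{Proofs of the main theorems}

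Let $\mathcal E$ be the open set of families having an elliptic product. By a theorem of Avila \cite[Proposition 6]{Yo04}, recalled in \cite[Section 1]{ABY10}, the closure of $\mathcal E$ is the complement of $\mathcal H$. For a single matrix the corresponding statement is clear.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
For (1), apply Avila's theorem to the smaller family, and then Proposition \ref{prop:analytic}. For (2), note that a non-hyperbolic matrix is a limit of elliptic ones, and apply Proposition \ref{prop:smooth}.

For (3), fix a countable base of open sets of $\SL_2(\R)^k$. Let $Z$ be the union of the null sets given by Proposition \ref{prop:hyperbolic}, over the members of the base to which it applies. Let $p\notin Z$. The open set $U\cap\mathcal E$ is nonempty, so it contains a family $A'$ with no member of trace $\pm2$. If $A'$ has a hyperbolic member, then $\lambda(\cdot,p)$ is not $C^\infty$ on $U$, by the definition of $Z$. Otherwise all members of $A'$ are elliptic. Then (1) applies to $A'$, and so does (2) if $k\ge3$.

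It remains to treat $C^\infty$ regularity when $k=2$ and the matrices of $A$ are not both elliptic. We check that $A'$ can be chosen with a hyperbolic member. If $A$ has one, take $A'$ close to $A$. If not, one matrix of $A$ has trace $\pm2$ and the other has trace in $[-2,2]$. A small perturbation makes the first hyperbolic and the second elliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Joint analyticity on $\mathcal H\times\Delta$ is \cite[Theorem 1.3]{A26}, in the version for several parameters noted after its statement. Conversely, every neighborhood of $(A,p)$ contains a set $U\times\{\tilde p\}$, where $U$ is an open neighborhood of $A$ and $\tilde p\notin Z$. If $A\notin\mathcal H$, Theorem \ref{thm:fixed}(3) applies to this set.
\end{proof}

\end{document}
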